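\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{Negatively Curved Manifolds without Finite Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There are closed Riemannian $4$--manifolds of negative sectional curvature which have no nontrivial connected finite cover. Their fundamental groups are torsion free hyperbolic groups, acting cocompactly on pinched Hadamard manifolds, in which no proper subgroup is separable.

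The examples are branched covers of the moduli space of five points on the sphere. We construct a fibered algebraic surface whose fundamental group is finite because certain singular fibers lie close together. A Galois conjugation moves these fibers apart without changing the finite quotients. The conjugate surface is given a negatively curved metric by slowly varying the cone metrics of Deligne--Mostow and Thurston.
\end{abstract}
\maketitle

\section{Main Results}

An intersection of finite index subgroups of a group $G$ is said to be \emph{separable}, and $G$ is \emph{residually finite} when $\{1\}$ is such an intersection. Finitely generated linear groups are residually finite, by Mal$'$cev's theorem. A closed negatively curved manifold therefore has many finite covers if it is locally symmetric or, by geometrization, if its dimension is at most $3$.

In general, the fundamental group of such a manifold is a hyperbolic group acting cocompactly on a pinched Hadamard manifold. Manning and Mart\'inez-Pedroza, extending work of Agol, Groves and Manning, gave a conditional answer to the separability question for geometrically finite groups of this kind.

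\begin{theorem}\cite{AGM,MM}\label{t:MM}
Let $G$ be torsion free and hyperbolic relative to finitely generated virtually nilpotent subgroups. If there is no hyperbolic group which fails to be residually finite, then the relatively quasiconvex subgroups of $G$ are separable.
\end{theorem}

The hypothesis has recently been disproved \cite{OAI}; see also \cite{SaT}. By \cite{KW,Ol}, it follows that some infinite hyperbolic group has no nontrivial finite quotient. These groups come from $2$--complexes and small cancellation quotients, and they do not settle what happens for manifolds. We show that the conclusion of Theorem \ref{t:MM} fails completely for some closed manifolds, in the lowest possible dimension.

\begin{theorem}\label{t:main}
There is a closed Riemannian $4$--manifold $M$ of negative sectional curvature such that $\pi_1M$ has no proper subgroup of finite index.

There are infinitely many homotopy types of such manifolds. They can be taken homeomorphic to smooth complex projective surfaces which are conjugate, under $\Aut(\CC)$, to simply connected surfaces.
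\end{theorem}

The following consequences are proved in Section \ref{s:app}.

\begin{corollary}\label{c:main}
Let $M$ be as in Theorem \ref{t:main}.
\begin{enumerate}
\item No proper subgroup of $\pi_1M$ is separable.
\item Every finite dimensional linear representation of $\pi_1M$, over any field, is trivial.
\item Every map from $M$ to an aspherical complex with residually finite fundamental group is null-homotopic.
\end{enumerate}
\end{corollary}

The proof does not use \cite{OAI}. It rests on the fact that conjugate varieties have the same finite covers, although their fundamental groups may differ. For a complex variety $Y$ and $\sigma\in\Aut(\CC)$, let $Y^\sigma$ be the variety obtained by applying $\sigma$ to the coefficients of its equations.

\begin{theorem}\label{t:pair}
There are smooth connected projective surfaces $Y$, of arbitrarily large Euler characteristic, each with an automorphism $\sigma\in\Aut(\CC)$ such that
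\begin{enumerate}
\item $\pi_1Y$ is finite, and
\item $Y^\sigma$ is homeomorphic to a Riemannian manifold of negative sectional curvature.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
The universal cover $\widetilde Y$ is a finite \'etale cover of $Y$. Hence $M=\widetilde Y^\sigma$ is a finite cover of $Y^\sigma$, and inherits a negatively curved metric. By Theorem \ref{t:SGA} below, the profinite completion of $\pi_1M$ is trivial. The numbers $\chi(M)=|\pi_1Y|\,\chi(Y)$ are unbounded.
\end{proof}

Here is the idea behind Theorem \ref{t:pair}. The surface $Y$ is a branched cover of $\overline{\mathcal M}_{0,5}$, and it fibers over $\PP^1$. Certain \emph{marked} singular fibers, of two kinds, contain curves along which the branching order is only $2$. Either kind alone is compatible with negative curvature, but the two kinds need different metrics. In $Y$ they alternate along a long row, and this forces the fundamental group to be finite. In $Y^\sigma$ the two kinds are far apart, so there is room to pass slowly from one metric to the other.

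\begin{remark}
Conjugate varieties with different fundamental groups are due to Serre \cite{Se}, and projective groups which are not residually finite to Toledo \cite{To}. The closest earlier result is that of Hu and Wu \cite{HW}, who construct projective surfaces whose fundamental groups are infinite and have trivial profinite completion. The additional content of Theorem \ref{t:main} is the curvature.

We know of no earlier closed negatively curved manifold without finite covers. Branched covers of locally symmetric spaces, as in \cite{GT,StT}, inherit finite covers from the base. Ontaneda's manifolds \cite{On} are strict hyperbolizations, whose fundamental groups are virtually special \cite{LR}. Among our tools, abelian covers of $\overline{\mathcal M}_{0,5}$ go back to Hirzebruch \cite{Hi}, the smoothing of cone angles to \cite{MS,GT}, and the closing of complex hyperbolic cusps to \cite{HS}. We do not claim that our metrics are K\"ahler, and we do not treat dimensions greater than $4$.
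\end{remark}

Section \ref{s:pre} collects background. In Section \ref{s:path} we join the two metrics by a path. Section \ref{s:fill} contains the group theory which makes $\pi_1Y$ finite. In Section \ref{s:surf} we construct $Y$ and prove Theorem \ref{t:pair}, and Section \ref{s:app} gives the applications. A curvature computation is deferred to Appendix \ref{a:cone}.

\section{Preliminaries}\label{s:pre}

\subsection{Galois conjugation}
We need two standard results.

\begin{theorem}\cite[Exp.~XII]{SGA}\label{t:SGA}
For a connected complex variety $Y$ and $\sigma\in\Aut(\CC)$, the groups $\pi_1Y$ and $\pi_1Y^\sigma$ have isomorphic profinite completions.
\end{theorem}

\begin{theorem}\cite{SUZ}\label{t:SUZ}
Let $E$ be an elliptic curve over a number field $k\subset\CC$. Let $P_n\in E(\bar k)$ be distinct points whose N\'eron--Tate heights tend to $0$. Then the $\operatorname{Gal}(\bar k/k)$--orbits of the $P_n$ become equidistributed for the Haar measure on $E(\CC)$.
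\end{theorem}

\subsection{Five points on the sphere}
Let $X=\overline{\mathcal M}_{0,5}$, which is the plane blown up at four general points. Its boundary $D$ consists of ten rational $(-1)$--curves $D_{ij}=D_{ji}$, indexed by pairs in $\{1,\dots,5\}$. Two of these curves meet exactly when their pairs are disjoint, and then they meet once, transversally. Put $U=X\setminus D$ and $\Gamma=\pi_1U$.

Forgetting the $i$th point gives a conic bundle $f_i\colon X\to\PP^1$. The four curves $D_{ij}$ are sections, and the other six form three reduced singular fibers. We normalize $f_5$ so that its singular fibers are
\[
f_5^{-1}(1)=D_{13}\cup D_{24},\qquad f_5^{-1}(-1)=D_{23}\cup D_{14},\qquad f_5^{-1}(\infty)=D_{12}\cup D_{34}.
\]
In each of these the first component meets the section $D_{45}$. We call it the \emph{near} component, and the other the \emph{far} component.

On $U$, the map $f_i$ is a bundle of four-punctured spheres over a three-punctured sphere. Let $F_i\lhd\Gamma$ be the fiber group. For $j\ne i$, the restriction of $f_j$ to a fiber of $f_i$ just fills in the puncture on $D_{ij}$. Consequently:
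\begin{itemize}
\item $F_i\cap F_j$ is the normal closure of a meridian of $D_{ij}$, in either $F_i$ or $F_j$;
\item $f_{j*}$ identifies $F_i/(F_i\cap F_j)$ with the whole group $f_{j*}\Gamma$, which is free of rank two.
\end{itemize}

\begin{lemma}\label{l:gens}
There are meridians $a,b,c,z,x$ of $D_{13},D_{23},D_{12},D_{45},D_{35}$, respectively, such that:
\begin{enumerate}
\item $abc=z$, the element $z$ commutes with $a,b,c$, and $c$ commutes with $x$;
\item $\langle a,b\rangle$ is free of rank two, $\Gamma=F_5\rtimes\langle a,b\rangle$, and $F_3=\langle a,b,x\rangle$;
\item $f_{3*}c=f_{3*}z$ and $f_{4*}c=f_{4*}x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the base point near $D_{12}\cap D_{45}$. A neighborhood of any $D_{ij}$, with $D$ removed, retracts to the complement of three Hopf circles in $S^3$. Choose the standard generators $a,b,c$ for the neighborhood of $D_{45}$. Their product is the central meridian $z$. Since $D_{45}$ is a section of $f_5$, we get the semidirect product.

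The fiber of $f_3$ through the base point is close to $D_{12}\cup D_{45}$, and is a union of two pairs of pants. The one along $D_{45}$ has group $\langle a,b\rangle$. The group of the other is generated by the common boundary and a meridian $x$ of $D_{35}$. This meridian lies in the neighborhood of $D_{12}$, so it commutes with $c$. This proves (1) and (2).

The curves $D_{12},D_{45}$ form a fiber of $f_3$, and $D_{12},D_{35}$ form a fiber of $f_4$. So in each equation of (3) the two sides are conjugate, commuting elements of a free group, and hence equal.
\end{proof}

\subsection{Cone metrics}
Let $Z$ be an oriented $4$--manifold, and let $\Delta$ be a finite union of embedded oriented surfaces with normal crossings. Fix tubular neighborhoods of these surfaces whose circle actions, near each double point, are the two rotations of a single chart in $\CC^2$. Each surface then has local normal coordinates $re^{i\vartheta}$.

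\begin{definition}
A \emph{cone metric} on $(Z,\Delta)$, with \emph{angle} $2\pi\theta_C>0$ along each surface $C$, is a Riemannian metric on $Z\setminus\Delta$ of the following form. Near each point of $\Delta$, it is the pullback of a smooth, rotation invariant metric (the \emph{local model}) under the substitutions $re^{i\vartheta}\mapsto re^{i\theta_C\vartheta}$. It is \emph{negatively curved} if it and its local models have negative sectional curvature. In a \emph{path} of cone metrics, the metrics, angles and local models vary smoothly.
\end{definition}

A cone metric with all angles $2\pi$ is a smooth metric on $Z$. Systems of tubular neighborhoods are unique up to isotopy, also in families, so we always carry cone metrics to one fixed system. For $(X,D)$ we choose the system so that the normal discs of the sections $D_{i5}$ lie in fibers of $f_5$. The next lemma is proved in Appendix \ref{a:cone}.

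\begin{lemma}\label{l:angle}
Let $g$ be a negatively curved cone metric on $(Z,\Delta)$, with $Z$ closed. Let $C$ be one of the surfaces and let $0<s_0<1$. There is a negatively curved cone metric whose angle along $C$ is $s_0$ times that of $g$, and whose other angles are those of $g$. If $g$ and $s_0$ vary in a path, the new metrics can be chosen to form a path.
\end{lemma}

Our starting metrics are the following. The complex hyperbolic plane is normalized to have curvature in $[-4,-1]$.

\begin{theorem}\cite{DM,Th}\label{t:DM}
Let $\mu\in(0,1)^5$ satisfy $\sum\mu_i=2$ and $\theta_{ij}:=1-\mu_i-\mu_j\geq0$ for all $i\neq j$. The complement in $X$ of the curves with $\theta_{ij}=0$ carries a complete cone metric $G_\mu$ with angles $2\pi\theta_{ij}$, locally modelled on the complex hyperbolic plane. Each deleted curve gives a cusp, and the holonomy of its meridian is a nontrivial vertical Heisenberg translation.
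\end{theorem}

The developing map is given by hypergeometric integrals. At a double point it has the form $(u^{\theta_{ij}},v^{\theta_{kl}})$ in suitable holomorphic coordinates; to match our definition one replaces the radial coordinates by the corresponding powers. The integrals depend smoothly on $\mu$. Hence so does $G_\mu$, on compact sets disjoint from the curves which become cusps.

\section{Deformation of Cone Metrics}\label{s:path}

\begin{proposition}\label{p:path}
There is a path $g_t$, $-1\le t\le1$, of negatively curved cone metrics on $(X,D)$ whose angles $2\pi\theta_{ij}(t)$ satisfy
\[
\theta_{13}(1)=\tfrac12,\qquad \theta_{23}(-1)=\tfrac12,\qquad \theta_{13}(t)\ge\tfrac16\ \text{ for all }t.
\]
\end{proposition}

Consider the segment of weights from
\[
\mu^0=(\tfrac25,\tfrac25,\tfrac25,\tfrac25,\tfrac25)\qquad\text{to}\qquad\mu^+=(\tfrac14,\tfrac12,\tfrac14,\tfrac12,\tfrac12).
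\]
Along it $\theta_{13}$ increases from $1/5$ to $1/2$. The angles of the three curves $D_{24},D_{25},D_{45}$ which meet $D_{13}$ decrease to $0$. The other six $\theta_{ij}$ increase from $1/5$ to $1/4$. Thus $G_{\mu^+}$ has the desired angle along $D_{13}$, but it has three cusps. We will stop just before $\mu^+$ and adjust that one angle.

We first describe the ends. Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ be positive numbers with
\[
\kappa:=\tfrac12(1-\alpha_1-\alpha_2-\alpha_3)\geq0 .
\]
Let $(\Sigma,h)$ be the sphere of area $\pi$ and constant curvature $-4\kappa$ with three cone angles $2\pi\alpha_i$. Let $\eta$ be a connection form on the Hopf bundle over $\Sigma$ whose curvature is twice the area form. Let $T(\alpha)$ denote the metric
\begin{equation}\label{e:tube}
\frac{dm^2}{4m(m-\kappa)}+m(m-\kappa)\,\eta^2+m\,h,\qquad m>\kappa .
\end{equation}
If $\kappa>0$, the substitution $m=\kappa\cosh^2r$ turns this into the complex hyperbolic metric in Fermi coordinates about a complex line. It is then a cone metric on the disc bundle of Euler number $-1$, with angle $2\pi\kappa$ along the zero section. If $\kappa=0$, the substitution $m=e^{2r}$ gives horospherical coordinates on a cusp. On compact ranges of $m>\kappa$, the metric depends smoothly on $\alpha$, including at $\kappa=0$.

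\begin{lemma}\label{l:tube}
There is $m_0>0$ with the following property. For all $\mu$ on the segment sufficiently close to $\mu^+$, the curves $D_{24},D_{25},D_{45}$ have disjoint neighborhoods on which $G_\mu$ is isometric to the part $\{m\le m_0\}$ of a model $T(\alpha)$. Here $\alpha$ records the angles of the three crossing curves. The collars $\{m_0/2\le m\le m_0\}$ vary smoothly with $\mu$, including at $\mu^+$.
\end{lemma}

\begin{proof}
Let $C$ be one of the three curves. Its meridian is central in the fundamental group of a neighborhood of $C$ with $D$ removed. The holonomy of the meridian is a vertical translation for $\mu=\mu^+$, and a rotation through a small angle about a complex line for other nearby $\mu$. Its logarithm is a Killing field $K$ which depends smoothly on $\mu$ and is invariant under the holonomy of the neighborhood. So $K$ is defined on the neighborhood itself.

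For $\mu^+$, the level sets of $|K|$ far into the cusp are compact horospherical sections. A fixed collar of such level sets persists for nearby $\mu$, where the level sets develop into hypersurfaces equidistant from the complex line. The orbit space of $K$ on a level set is a sphere of constant curvature with the three given cone angles. Since $C^2=-1$, the metric on the collar is \eqref{e:tube}.

Inside the collar, $|K|$ has no critical points except its zeros, and its gradient is tangent to the crossing curves. Following the gradient lines inward identifies the enclosed region with the rest of the model.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:path}]
Follow $G_\mu$ from $\mu^0$ to a weight $\mu\ne\mu^+$ very close to $\mu^+$. Next we multiply the angle along $D_{13}$ by a factor $\nu$, which runs from $1$ to $1/(2\theta_{13})$.

Outside the three tubes $\{m<m_0/2\}$, the curve $D_{13}$ meets no other curve. There we multiply the lengths of the circles around $D_{13}$ by $\nu$, and cut off this change at a fixed small distance from $D_{13}$.

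In each tube the model is $T(\theta_{13},\alpha_2,\alpha_3)$ with $\alpha_2,\alpha_3<1/4$. We replace it by $T(\nu\theta_{13},\alpha_2,\alpha_3)$. Since $\nu\theta_{13}\le1/2$, we still have $\kappa>0$. So this is a complex hyperbolic cone metric on the same disc bundle.

On the collars we join the two metrics by a partition of unity which is invariant under the rotations about the crossing curves. As $\mu\to\mu^+$, the factor $\nu$ tends uniformly to $1$. By Lemma \ref{l:tube}, on the compact complement of the tubes $\{m<m_0/2\}$ the resulting metrics and their local models converge smoothly to those of $G_{\mu^+}$. They are therefore negatively curved once $\mu$ is close enough to $\mu^+$.

After reparametrization this gives $g_t$ for $0\le t\le1$. Exchanging the indices $1$ and $2$ gives $g_t$ for $-1\le t\le0$. On both halves $\theta_{13}\ge1/5$.
\end{proof}

\section{Fillings with Finite Fiber Group}\label{s:fill}

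From now on write $F=F_5$ and $c'=aca^{-1}$, and let $\ad(\gamma)$ denote conjugation by $\gamma$. For $\ell\ge0$ put
\[
R_\ell=\{\,(ab)^ia^2(ab)^{-i},\ (ab)^ib^2(ab)^{-i}\ :\ |i|\le\ell\,\}.
\]
The union of these sets generates the kernel $R$ of the map from $\langle a,b\rangle$ to the infinite dihedral group $\langle a,b\mid a^2,b^2\rangle$.

\begin{proposition}\label{p:finite}
Let $p$ be an odd prime. The following holds for all sufficiently large $\ell$. Let $e\geq 1$ be prime to $p$, let $\Gamma'<\Gamma$ contain $F$, $R_\ell$, $c^e$ and $c'^e$, and let $\varphi$ be a homomorphism defined on $\Gamma'$. Suppose that
\begin{itemize}
\item $\varphi$ kills $z^p$, $R_\ell$, $c^e$ and $c'^e$, and
\item $\varphi$ sends the four puncture loops of $F$ to elements of finite order.
\end{itemize}
Then $\varphi(F)$ is finite.
\end{proposition}

It is essential that $\ell$ does not depend on $e$.

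\begin{proof}
Let $H=F\cap F_3$. This subgroup is normal in $\Gamma$, and it is the normal closure of $x$ both in $F$ and in $F_3$.

\smallskip
\emph{Step 1: killing all of $R$.} Let $\bar\Gamma=\Gamma/\langle\!\langle a^2,b^2,z^p\rangle\!\rangle$. Since $F_3=\langle a,b,x\rangle$, the group $H$ is generated by the conjugates of $x$ under $\langle a,b\rangle$. In $\bar\Gamma$, every element of $\langle a,b\rangle$ equals some $(ab)^i$ or $a(ab)^i$. Also $ab=zc^{-1}$, and $c$ commutes with $x$ and $z$. Hence the image $\bar H$ of $H$ is generated by the finite set
\[
S=\{\,z^ixz^{-i},\ az^ixz^{-i}a^{-1}\ :\ 0\le i<p\,\}.
\]
In $\bar\Gamma$ we have $c=(ab)^{-1}z$ and $c'=abz$, so
\begin{equation}\label{e:cc}
cc'=z^2,\qquad c'^p=c^{-p}.
\end{equation}
Now $c^p$ commutes with $x$ and $z$, and it is inverted by $a$. Thus both $c^p$ and $c'^p$ centralize $\bar H$.

\smallskip
\emph{Step 2: finitely many relations suffice.} Let $J$ be the kernel of $F\to\bar\Gamma$. Since $\Gamma=F\rtimes\langle a,b\rangle$ and $z$ commutes with $a$ and $b$, the group $J$ is the normal closure in $F$ of $z^p$ and $[F,R]$. So any given finite subset of $J$ is killed by every $\varphi$ as in the statement, once $\ell$ is large.

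Fix a finite symmetric generating set of $F$. For each generator $g$ and each $s\in S$, choose $w\in\langle S\rangle$ with $gsg^{-1}w^{-1}\in J$. Let $W$ be the finite set of elements of $J$ obtained in this way, and let $J_0$ be its normal closure in $F$. Then $\langle S\rangle J_0$ is normal in $F$ and contains $x$, so it contains $H$.

Choose $\ell$ so large that $\varphi$ kills the following elements, all of which lie in $J$ by Step 1:
\begin{itemize}
\item the elements of $W$;
\item $\gamma W\gamma^{-1}$ and $\gamma s\gamma^{-1}s^{-1}$, for $\gamma\in\{c^p,c'^p\}$ and $s\in S$;
\item $\ad(cc')(g)\cdot\ad(z^2)(g)^{-1}$, for the generators $g$ of $F$.
\end{itemize}
Then $P=\varphi(H)$ is generated by $\varphi(S)$, and on $H$ we have
\begin{equation}\label{e:inv}
\varphi\circ\ad(c^p)=\varphi\circ\ad(c'^p)=\varphi,\qquad \varphi\circ\ad(cc')=\varphi\circ\ad(z^2).
\end{equation}

\smallskip
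\emph{Step 3: coprimality.} The elements $\gamma\in\Gamma$ with $\varphi\circ\ad(\gamma)=\varphi$ on $H$ form a subgroup. It contains $c^p,c'^p,c^e,c'^e$, and hence $c$ and $c'$. By \eqref{e:inv} it contains $z^2$. It also contains $z^p$, and $p$ is odd. Therefore $\varphi(z)$ centralizes $P$.

Consider the conjugation action $\omega\colon F\to\Aut(P)$. It kills $z$, so it factors through $f_{4*}$. Moreover $\omega\circ\ad(c)=\omega$, because for $g\in F$ and $h\in H$,
\[
\varphi(cgc^{-1})\,\varphi(h)\,\varphi(cgc^{-1})^{-1}=\varphi(c\,ghg^{-1}c^{-1})=\varphi(ghg^{-1}).
\]
Since $f_{4*}c=f_{4*}x$, it follows that $\omega(x)$ is central in $\omega(F)$. All conjugates of $x$ thus act on $P$ in the same way, so $P$ is cyclic modulo its center, and hence abelian. It is generated by finitely many torsion elements, so it is finite.

Finally, $\varphi(F)/P$ is a quotient of $F/H\cong f_{3*}\Gamma$, on which $c$ and $z$ act in the same way. Since $\varphi$ kills $c^e$ and $z^p$, the image of $z$ in $\varphi(F)/P$ is central. This group is generated by $z$ and one other puncture loop. So it too is abelian and finite.
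\end{proof}

\section{Construction of the Surfaces}\label{s:surf}

Let $\theta_0>0$ be the minimum of all the $\theta_{ij}(t)$ in Proposition \ref{p:path}. We choose, in order:
\begin{itemize}
\item a prime $p>\max\{3,1/\theta_0\}$;
\item an integer $\ell$ as in Proposition \ref{p:finite}, with $p\mid 2\ell+1$;
\item a large integer $N>1/\theta_0$ prime to $p$, and we put $L=6N$;
\item a large multiple $n$ of $3p$.
\end{itemize}

\subsection{The base curve}
Let $E=\CC/\ZZ[\zeta]$, where $\zeta$ is a primitive cube root of unity. Identify $B=E/\langle\zeta\rangle$ with $\PP^1$ by a coordinate $s$ in which the branch points are $0,1,\infty$ and the origin of $E$ lies over $0$. Multiplication by $n$ descends to a map $\Lambda_n\colon B\to B$ of degree $n^2$. Set
\[
\beta=C_N\circ\Lambda_n\colon B\to\PP^1,\qquad C_N(s)=\tfrac12(s^N+s^{-N}).
\]
All these maps are defined over a number field $k\ni\zeta$ which does not depend on $n$.

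The map $\beta$ is branched only over $1,-1,\infty$. We call the points over these three values \emph{vertices}, and write $e_v$ for the ramification index at a vertex $v$. Over $\{0,1,\infty\}$ the map $\Lambda_n$ has index $3$, except at three unramified points, which lie over $0$ because $3\mid n$. So the vertices are as follows:
\begin{itemize}
\item over $1$, there are $(N-1)n^2$ vertices with $e_v=2$, and the others have $e_v=6$;
\item over $-1$, there are $Nn^2$ vertices, all with $e_v=2$;
\item over $\infty$, every vertex has $e_v=N$ or $3N$.
\end{itemize}
Let $B^\circ$ be the complement of the vertices.

Identify $\langle a,b\rangle$ with the fundamental group of $\PP^1\setminus\{1,-1,\infty\}$ by $f_{5*}$. The subgroup $R$ corresponds to the covering $w\mapsto\cosh w$. The elements of $R_\ell$ lift to loops in the $w$--plane around distinct points of $\pi i\ZZ$. Now $C_N(s)=\cosh(N\log s)$. So for $N$ large, and a base point with $\arg s$ near $\pi$, these elements lift to loops around distinct points in the slit plane $\Omega=\{0<\arg s<2\pi\}$. This fixes $N$.

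Lift the inclusion $\Omega\subset B$ to a map $y\colon\Omega\to\CC$. Then $y/n$ projects to a section of $\Lambda_n$ over $\Omega$. We use this section to choose the base point of $B^\circ$. The elements of $R_\ell$ then belong to $\pi_1B^\circ<\langle a,b\rangle$, and each is a loop around a vertex with $e_v=2$. We call these vertices \emph{marked}. There are $2\ell+1$ of them over each of $1$ and $-1$. The remaining vertices with $e_v=2$ are \emph{ordinary}.

\subsection{An abelian cover}
Let $U_B\to U$ be the covering obtained by pulling back $\beta$ along $f_5$. Its group is $\Gamma_B=F\rtimes\pi_1B^\circ$. For a vertex $v$, let $\rho_v$ and $\rho_v'$ be meridians, in $U_B$, of the near and far components over $v$. They are $e_v$th powers of meridians in $U$. If they are based near the double point of the fiber, then in additive notation
\begin{equation}\label{e:delta}
\rho_v-\rho_v'=e_v\delta_v,
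\end{equation}
where $\delta_v\in F$ is the vanishing loop.

Let $x_i\in H_1(F)$ be the class of the puncture on $D_{i5}$, so that $x_4=[z]$. The monodromy acts trivially on $H_1(F)$. The loop around a vertex, viewed in $\langle a,b\rangle$, is conjugate to a power of $a$, of $b$, or of $(ab)^{-1}=cz^{-1}$. It follows that $H_1(U_B)$ is generated by the $x_i$ and the $\rho_v$, subject only to
\begin{equation}\label{e:H1}
x_1+x_2+x_3+x_4=0,\qquad \sum_v\rho_v=(\deg\beta)\,x_4 .
\end{equation}

Let $A=(\ZZ/p)^3\times(\ZZ/L)^2$. We refer to the two components of an element as its $p$--part and its $L$--part. Define $\lambda\colon H_1(U_B)\to A$ as follows.
\begin{itemize}
\item The $p$--parts of $\lambda(x_1),\dots,\lambda(x_4)$ generate $(\ZZ/p)^3$ and have sum zero.
\item Their $L$--parts are $(1,0),\ (0,1),\ (-1,-1),\ (0,0)$.
\item If $v$ is ordinary, $\lambda(\rho_v)$ is the $p$--part of $2\lambda(\delta_v)$. Otherwise $\lambda(\rho_v)=0$.
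\end{itemize}
The class of $\delta_v$ depends only on $\beta(v)$. The number of ordinary vertices over each of $\pm1$ is divisible by $p$, and so is $\deg\beta$. Hence the relations \eqref{e:H1} are respected.

Let $Y$ be the normalization of $X$ in the finite covering of $U$ defined by $\ker\lambda<\Gamma_B$. It is a connected projective surface with maps to $X$ and to $B$.

\begin{lemma}\label{l:smooth}
The surface $Y$ is smooth, and $Y\to X$ is locally of the form $(u,v)\mapsto(u^j,v^{j'})$. Its ramification index is $p$ over $D_{45}$ and $pL$ over the other three sections. Over a vertex $v$, its indices along the near and far components are
\[
(2p,\,L)\ \text{ if $v$ is ordinary},\qquad (e_v,\,pL)\ \text{ otherwise}.
\]
\end{lemma}

\begin{proof}
Over a double point of $D$, each local piece of the covering corresponds to a finite index subgroup of the group $\ZZ^2$ generated by the two meridians. We must show that this subgroup is $j\ZZ\times j'\ZZ$, with the stated indices.

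Suppose $v$ lies over the fiber $D_{ij}\cup D_{h4}$, where $\{i,j,h\}=\{1,2,3\}$. Then $\delta_v=\pm(x_h+x_4)$ in homology, so $\lambda(\delta_v)$ has order $pL$. At the double point of this fiber, the subgroup for $U_B$ is $\langle\rho_v,\delta_v\rangle$, which contains $\langle\rho_v,\rho_v'\rangle$ with index $e_v$. Its image under $\lambda$ is $\langle\lambda(\delta_v)\rangle$. By \eqref{e:delta}, the kernel contains
\[
\langle\, p\rho_v,\ (L/2)\rho_v'\,\rangle\ \text{ if $v$ is ordinary},\qquad
\langle\, \rho_v,\ (pL/e_v)\rho_v'\,\rangle\ \text{ otherwise}.
\]
In both cases this subgroup has index $pL$ in $\langle\rho_v,\delta_v\rangle$, so it is the whole kernel.

Where a section meets a component over $v$, the subgroup for $U_B$ is generated by the puncture loop together with $\rho_v$ or $\rho_v'$. It suffices to check that their images generate cyclic groups with trivial intersection. For the $p$--parts this holds because $x_h+x_4$ is independent of each of $x_1,\dots,x_4$ modulo $p$. The $L$--part of $\lambda(\rho_v)$ is zero. The $L$--part of $\lambda(\rho_v')$ is a multiple of that of $\lambda(x_h)$, while the far component meets only the sections $D_{i5}$ and $D_{j5}$. So it holds for the $L$--parts too.
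\end{proof}

\begin{lemma}\label{l:finite}
The group $\pi_1Y$ is finite.
\end{lemma}

\begin{proof}
Let $\varphi\colon\Gamma_B\to Q$ be the quotient which imposes on each meridian of $U_B$ the order of its image in $A$. By van Kampen's theorem, $\pi_1Y$ is the kernel of $Q\to A$.

The elements $\rho_v$ and $\rho_v'$ project to the same loop around $v$ in $B^\circ$, and their images in $A$ have coprime orders. Such loops generate $\pi_1B^\circ$. Hence $Q=\varphi(F)$.

The elements of $R_\ell$ are meridians of near components over marked vertices. The elements $c^{3N}$ and $c'^{3N}$ are powers of meridians of near components over vertices above $\infty$. All of these are killed by $\varphi$, as is $z^p$. Now apply Proposition \ref{p:finite} with $e=3N$.
\end{proof}

\subsection{Separating the marked vertices}
Let $V_+$ and $V_-$ be the preimages in $E$ of the marked vertices over $1$ and $-1$. As $n$ grows, both sets shrink toward the origin. Their conjugates behave differently.

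\begin{lemma}\label{l:spread}
There is $\epsilon>0$ such that, for all large $n$, some $\sigma\in\Aut(\CC/k)$ satisfies $\operatorname{dist}(\sigma V_+,\sigma V_-)>\epsilon$ in the flat metric of $E$.
\end{lemma}

\begin{proof}
The differences between points of $V_+$ and points of $V_-$ are the images in $E$ of $d_1/n,\dots,d_q/n$, for some nonzero complex numbers $d_i$ independent of $n$. The image of each $d_i$ in $E$ is an algebraic point. For fixed $i$ and large $n$, the points $d_i/n$ are distinct, and their heights are $O(n^{-2})$.

Choose $\epsilon$ so that the closed $\epsilon$--ball about the origin has normalized Haar measure less than $1/q$. By Theorem \ref{t:SUZ}, for large $n$ the set of $\sigma\in\operatorname{Gal}(\bar k/k)$ which send $d_i/n$ into that ball has measure less than $1/q$. Some $\sigma$ avoids all $q$ of these sets. Extend it to $\CC$.
\end{proof}

Since $\sigma$ fixes $X$, the curves $D_{ij}$, and $\beta$, the surface $Y^\sigma$ also maps to $X$ and $B$. Its ramification is described by Lemma \ref{l:smooth}, with the marked vertices now being the images of $\sigma V_\pm$.

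\subsection{The metric}
\begin{proof}[Proof of Theorem \ref{t:pair}]
Part (1) is Lemma \ref{l:finite}. For part (2), first apply Lemma \ref{l:angle} to the path $g_t$, along each of the four sections in turn. Since $p>1/\theta_0$, we may arrange that the angle is constantly $2\pi/p$ along $D_{45}$ and $2\pi/(pL)$ along the other sections. We keep the name $g_t$ for the new path, which does not depend on $n$. The pullback of each $g_t$ to $Y^\sigma$ is a cone metric with angle $2\pi$ over the sections. Here, over a curve with ramification index $j$, we use the normal coordinate $re^{i\vartheta/j}$ to define the smooth structure.

Next we construct a slowly varying function $\tau\colon B\to[-1,1]$. By Lemma \ref{l:spread}, there is a smooth $\zeta$--invariant function $\tau_0\colon E\to[-1,1]$, equal to $\pm1$ on $\sigma V_\pm$, whose first two derivatives are bounded independently of $n$. Let $V_0\subset E$ be the finite set of points where $C_N(s)\in\{1,-1,\infty\}$. Fix a smooth $\zeta$--equivariant map $d\colon E\to\CC$ with $d(w)=v-w$ on a small disc about each $v\in V_0$. The function
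\[
w\longmapsto\tau_0\bigl(w+d(nw)/n\bigr)
\]
is $\zeta$--invariant, so it descends to a function $\tau$ on $B$. It has three properties.
\begin{itemize}
\item It equals $\pm1$ at the conjugated marked vertices over $\pm1$.
\item It is locally constant where $nw$ lies in one of the discs, and in particular near every vertex.
\item Its first two derivatives with respect to the coordinate $nw$ are $O(1/n)$.
\end{itemize}

Define $g$ at a point of $Y^\sigma$ over $w\in B$ to be the pullback of $g_{\tau(w)}$. Where $\tau$ is locally constant, this is a negatively curved cone metric. Elsewhere, the point lies over a fixed compact subset of $\PP^1\setminus\{1,-1,\infty\}$, on which $nw$ is a local coordinate. Over this set, finitely many charts, independent of $n$, exhibit the pullbacks of the $g_t$ as a compact family of smooth negatively curved metrics. In these charts, the $2$--jet of $g$ at a point differs by $O(1/n)$ from the $2$--jet of a member of the family. So for large $n$, the cone metric $g$ is negatively curved.

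The only remaining singularities are along components of the fibers over vertices. The angle along such a curve is $2\pi\theta_{ij}(\tau(v))$ times its ramification index. We check from Lemma \ref{l:smooth} that it is at least $2\pi$.
\begin{itemize}
\item The near components over marked vertices have index $2$. There the relevant value is $\theta_{13}(1)=1/2$ or $\theta_{23}(-1)=1/2$.
\item The near components over the vertices above $1$ with $e_v=6$ have index $6$, and $\theta_{13}\ge1/6$.
\item All the other indices exceed $1/\theta_0$.
\end{itemize}
Apply Lemma \ref{l:angle} to each curve whose angle exceeds $2\pi$, one at a time, reducing the angle to $2\pi$. The result is a smooth metric of negative sectional curvature.

Finally, the general fiber $\Phi$ of $Y\to B$ is a connected curve of genus at least two, and its genus does not depend on $n$. The fibers over the vertices are reducible, so each contributes at least $1$ to $\chi(Y)-2\chi(\Phi)$; see \cite[III.11]{BHPV}. There are more than $n^2$ vertices, so $\chi(Y)\to\infty$.
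\end{proof}

\section{Applications}\label{s:app}

\begin{proof}[Proof of Corollary \ref{c:main}]
The only finite index subgroup of $\pi_1M$ is $\pi_1M$ itself, which gives (1). For the same reason, every homomorphism from $\pi_1M$ to a residually finite group is trivial. Together with Mal$'$cev's theorem, this gives (2). A map to an aspherical complex which is trivial on fundamental groups is null-homotopic, which gives (3).
\end{proof}

\begin{remark}
In particular, $H_1(M;\ZZ)=0$, every flat vector bundle on $M$ has trivial holonomy, and $M$ has no essential map to a closed nonpositively curved locally symmetric manifold. By Agol's theorem \cite{Ag}, the group $\pi_1M$ has no proper cocompact action on a CAT(0) cube complex.
\end{remark}

\appendix
\section{On decreasing a cone angle}\label{a:cone}

\begin{proof}[Proof of Lemma \ref{l:angle}]
Work in Fermi coordinates about $C$ in the local models, and let $m$ be the square of the distance to $C$. By rotation invariance,
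\[
g=\frac{dm^2}{4m}+m(1+mb_m)(d\vartheta+\mathcal A_m)^2+h_m .
\]
Here the function $b_m$, the local connection form $\mathcal A_m$ and the metric $h_m$ on $C$ depend smoothly on $m\geq0$. Extend them smoothly to slightly negative $m$. At double points, keep them invariant under the other rotation.

Fix a smooth increasing convex function $\psi_1$ on an interval $[-q_0,\infty)$, with $q_0>0$, which equals $s_0(m+q_0)$ near $-q_0$ and equals $m$ for $m\ge1$. Put $\psi(m)=\varepsilon\psi_1(m/\varepsilon)$ and
\begin{equation}\label{e:new}
g'=\frac{dm^2}{4\psi}+\psi(1+\psi b_m)(d\vartheta+\mathcal A_m)^2+h_m,\qquad m>-\varepsilon q_0 .
\end{equation}
This agrees with $g$ for $m\ge\varepsilon$.

Suppose for a moment that $\psi$ is replaced by an affine function $s(m+q)$. Substituting $m=sr^2-q$ and $\vartheta'=s\vartheta$ turns \eqref{e:new} into
\begin{equation}\label{e:aff}
g_{s,q}=dr^2+r^2(1+s^2r^2b_m)(d\vartheta'+s\mathcal A_m)^2+h_m .
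\end{equation}
This is a smooth rotation invariant metric near $r=0$, and it depends smoothly on $(s,q)$. Taking $s=s_0$ shows that, after a change of radial coordinate, $g'$ is a cone metric with the required angles.

We compare the curvature tensors of $g_{s,0}$ and $g_{1,0}=g$ along $r=0$. Components with an odd number of normal entries vanish by symmetry. The tangential component is the curvature of $h_0$, for every $s$. The components with two normal entries are linear in $s\,\partial_mh_m$ and $s\,d\mathcal A_0$. The normal plane has curvature $-3s^2b_0$. So the first tensor is the pullback of the second under the linear map which multiplies normal vectors by $\sqrt s$. In particular it has negative sectional curvature. By compactness, $g_{s,q}$ is negatively curved for all $s\in[s_0,1]$ when $|q|$ and $r$ are small.

Now take a point with $m\le\varepsilon$, and let $s(m+q)$ be the tangent line of $\psi$ there. Then $s\in[s_0,1]$, and both $q$ and $r^2$ are $O(\varepsilon)$. So $g_{s,q}$ is negatively curved at this point when $\varepsilon$ is small.

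The $2$--jets of $g'$ and $g_{s,q}$ at the point differ only in the second $m$--derivatives of the first two coefficients in \eqref{e:new}. That of the coefficient of $dm^2$ does not enter the curvature tensor. That of the other coefficient is larger for $g'$, by $\psi''(1+2\psi b_m)\ge0$. This changes the curvature, viewed as a quadratic form on bivectors, by
\[
-\tfrac12\,\psi''(1+2\psi b_m)\,\bigl(dm\wedge(d\vartheta+\mathcal A_m)\bigr)^2\le0 .
\]
Hence $g'$ is negatively curved.

Near a double point the construction takes place in the local model and commutes with the other rotation, so the other angle is unchanged. Along a path, all choices can be made smoothly, and a single $\varepsilon$ works by compactness.
\end{proof}

\end{document}
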